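\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[centering]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lord}{lord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
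\newcommand{\hY}{\widehat Y}
\newcommand{\hZ}{\widehat Z}
\newcommand{\oF}{\overline F}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\title[Finiteness of symplectic orbifold cones]{A finiteness theorem for symplectic singularities arising from cotangent bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Fu and Liu, the cotangent bundle of a projective manifold $X$ has a birational affinization with symplectic singularities exactly when $\bP T_X$ is of Fano type. We prove that in each dimension only finitely many Fano manifolds have this property. More generally, a bounded family of normal projective varieties has only finitely many members with such an affinization. These varieties therefore have no moduli and are defined over number fields. The key step applies to every conical symplectic variety of dimension at least four: it is fibred in algebraic tori by functions whose degree, divided by the weight of the symplectic form, depends only on the dimension.
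\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Springer map turns the cotangent bundle of a flag variety into a symplectic singularity. B.~Fu and J.~Liu \cite{FL} found that many other projective manifolds produce symplectic singularities in the same way. The purpose of this paper is to show that, for Fano manifolds of a given dimension, the classification of all such examples is a finite problem.

\subsection{Motivation and question}

Let $X$ be a normal projective variety. Its \emph{algebra of symmetric tensors} is
\[
S(X)\coloneqq\bigoplus_{k\geq 0}H^0(X_{\reg},\Sym^kT_{X_{\reg}})=\cO(T^*X_{\reg}).
\]
It is a graded Poisson algebra, and it comes with a morphism
\[
\varphi_X\colon T^*X_{\reg}\longrightarrow \cZ_X\coloneqq\Spec S(X).
\]
The following notion was introduced in \cite{FL} for smooth $X$.

\begin{defn}
We say that $\cZ_X$ is a symplectic orbifold cone if $S(X)$ is finitely generated, $\varphi_X$ is birational, and the Poisson bracket makes $\cZ_X$ a symplectic variety in the sense of \cite{Bea}.
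\end{defn}

For smooth $X$, this happens if and only if $\bP T_X$ is of Fano type \cite[Theorem 1.3]{FL}. Besides flag varieties, the examples in \cite{FL} are toric manifolds, horospherical manifolds with small boundary, and the quintic del Pezzo threefold. Fu and Liu also related the case where $\varphi_X$ is a resolution to the Campana--Peternell conjecture, for which T.~Jiang and J.~Li have recently announced a proof \cite{JL}. Their result says that this case consists of the flag varieties. It remains to understand how large the whole class is.

\begin{question}\label{q.main}
Consider the varieties $X$ for which $\cZ_X$ is a symplectic orbifold cone.
\begin{enumerate}
\item Can they vary in moduli?
\item Are there only finitely many Fano manifolds among them in each dimension?
\item For these Fano manifolds, is $S(X)$ generated in degrees bounded in terms of $\dim X$?
\end{enumerate}
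\end{question}

Finiteness theorems are known for toric and spherical Fano varieties \cite{BB,AB}, where they come from the combinatorics of a group action. No group is given in Question \ref{q.main}. The closest general result is due to Y.~Namikawa \cite{Nam}: there are finitely many conical symplectic varieties once the dimension and the degrees of the generators are bounded. The difficulty is to obtain this degree bound. The boundedness of Fano manifolds \cite{KMM} does not provide it, because each graded piece of $S(X)$ may jump along a different subvariety of the parameter space. A priori, a single family could contain a countable dense set of examples with generators of larger and larger degrees.

\subsection{Main results}

Our main theorem excludes this behaviour in every family.

\begin{thm}\label{t.main}
Let $n$ and $\delta$ be positive integers. Up to isomorphism, there are only finitely many $n$-dimensional normal projective varieties $X$ such that
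\begin{enumerate}
\item $X$ has a very ample divisor $A$ with $A^n\leq\delta$, and
\item $\cZ_X$ is a symplectic orbifold cone.
\end{enumerate}
\end{thm}

This answers all three parts of Question \ref{q.main}.

\begin{cor}\label{c.main}
Fix a positive integer $n$ and a real number $\epsilon>0$.
\begin{enumerate}
\item There are only finitely many $n$-dimensional Fano manifolds $X$ with $\bP T_X$ of Fano type. In particular, their algebras $S(X)$ are generated in degrees bounded in terms of $n$.
\item There are only finitely many $n$-dimensional projective $\epsilon$-lc varieties $X$ such that $-K_X$ is nef and big and $\cZ_X$ is a symplectic orbifold cone.
\item There are only countably many normal projective varieties $X$ such that $\cZ_X$ is a symplectic orbifold cone, and each of them is defined over a number field.
\end{enumerate}
\end{cor}

In (1), the Fano assumption cannot be removed, and the condition on $\bP T_X$ cannot be weakened to the bigness of $T_X$ (\S\,\ref{ss.examples}). The proof is not effective and does not produce the list.

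The main tool is a structure theorem for arbitrary conical symplectic varieties.

\begin{thm}\label{t.tori}
For every $n\geq2$ there is a positive integer $D=D(n)$ with the following property. Let $(Z=\Spec R,\omega)$ be a conical symplectic variety of dimension $2n$ and weight $l$. Then there are algebraically independent functions $g_1,\dots,g_p\in R_{Dl}$ such that the general fibre of
\[
g=(g_1,\dots,g_p)\colon Z\longrightarrow\bC^p
\]
is a disjoint union of isotropic subvarieties isomorphic to $(\bC^\times)^{2n-p}$. In particular $p\geq n$.

If a torus $\bS$ acts on $Z$ preserving the grading and $\omega$, then the $g_j$ can be chosen $\bS$-invariant.
\end{thm}

The map $g$ resembles the integrable system of a Coulomb branch \cite{BFN}. Its fibres need not be the orbits of a torus acting on $Z$ (Example \ref{e.Dk}).

Let us explain how the two theorems are proved. We start from a bounded complement of the Fano variety $\Proj R$, given by C.~Birkar \cite{Bir19}. As usual in the theory of complements, a divisor with very small log discrepancy is an lc place of it. The new observation is that the contact form becomes logarithmic along such a divisor. After extracting these divisors we obtain a logarithmic contact variety. Its anticanonical fibration has toric fibres, and Birkar's effective birationality \cite{Bir23} bounds the degree of enough functions on the base. This gives Theorem \ref{t.tori}.

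Unlike arbitrary functions, the characters of a torus extend to the nearby fibres of a family. For cotangent bundles in a bounded family, this yields a lower bound for the normalized volume of $\cZ_X$. Here we use the K-semistability of symplectic cones, proved in a recent preprint of C.~Xu and Z.~Zhuang \cite{XZ}. The volume bound implies the degree bound needed in Namikawa's theorem. Finally, each cone comes from only finitely many $X$.

\subsection{Organization of the paper}

The results that we quote are collected in \S\,\ref{s.prelim}. Theorem \ref{t.tori} is proved in \S\,\ref{s.tori}. Theorem \ref{t.main} and Corollary \ref{c.main} are proved in \S\,\ref{s.finite}, which ends with examples and an open question.

\subsection{Conventions and notations}

The ground field is $\bC$, and varieties are irreducible. Projective bundles parametrize quotient lines. For singularities of pairs we follow \cite{Kol13}. We write $A_{V,\Delta}(E)$ for the log discrepancy of a prime divisor $E$ over a pair $(V,\Delta)$, and call $E$ an \emph{lc place} if it is zero. A normal projective variety $V$ is \emph{of Fano type} if $(V,\Delta)$ is klt and $-(K_V+\Delta)$ is ample for some $\Delta\geq 0$. If it is moreover $\bQ$-factorial, then it is a Mori dream space \cite{HK,BCHM}.

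\section{Preliminaries}\label{s.prelim}

\subsection{Conical symplectic varieties}

A symplectic variety $(Z,\omega)$ is \emph{conical of weight} $l>0$ if $Z=\Spec R$ for a graded ring $R=\bigoplus_{k\geq0}R_k$ with $R_0=\bC$, and $\omega$ is homogeneous of degree $l$. Such a variety has canonical Gorenstein singularities \cite{Bea}. Let $\theta$ be $1/l$ times the contraction of $\omega$ with the Euler vector field, so that $d\theta=\omega$. A symplectic orbifold cone has weight one, and $\varphi_X^*\theta$ is the tautological one-form.

\begin{lem}\label{l.quotient}
Assume that $\dim Z=2n\geq4$ and that $\bC^\times$ acts effectively. Set $Y=\Proj R$.
\begin{enumerate}
\item The action is free in codimension one, and $R=\bigoplus_kH^0(Y,\cO_Y(kH))$ for an ample $\bQ$-Cartier Weil divisor $H$. Thus a homogeneous rational function $h$ of degree $k$ has an integral divisor $\Div(h)\sim kH$ on $Y$.
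\item Let $s\neq0$ be a homogeneous rational function of degree $l$. Then $\alpha=\theta/s$ is a rational one-form on $Y$. It is a section of $\Omega^1_Y(\Div(s))$ over $Y_{\reg}$, and
\[
\Div\bigl(\alpha\wedge(d\alpha)^{n-1}\bigr)=-n\Div(s).
\]
\item $Y$ is a klt Fano variety with $-K_Y\sim nlH$. For a non-constant homogeneous $h\in R$ we have $\lct(Y;\Div(h))\geq\lct_0(Z;h)$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that a root of unity $\lambda$ fixes a prime divisor pointwise. As $n\geq2$, the restriction of $\omega$ to this divisor is non-zero, so $\lambda^l=1$. At a general point of the divisor, the differential of $\lambda$ then has finite order, has determinant one and fixes a hyperplane. Hence $\lambda=1$. The rest of (1) is Demazure's description of normal graded rings.

Near a general point of a prime divisor of $Y$, take $s=t^l$ with $t$ a unit of degree one. Then $\alpha$ is regular, and $\omega^n=ns^{n-1}ds\wedge\alpha\wedge(d\alpha)^{n-1}$ shows that $\alpha\wedge(d\alpha)^{n-1}$ does not vanish. Replacing $s$ by $us$ multiplies these two forms by $u^{-1}$ and $u^{-n}$. This proves (2) and the formula for $K_Y$. The remaining assertions hold because $Z\setminus\{0\}\to Y$ is a Seifert bundle without branch divisor \cite{Kol04}.
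\end{proof}

\subsection{Logarithmic orders}\label{ss.lord}

Let $E$ be a prime divisor over a variety $V$, and let $\gamma$ be a rational section of $(\Omega^1_V)^{\otimes k}$. We denote by $\lord_E\gamma$ the order of $\gamma$ at the generic point of $E$, as a section of $\Omega^1(\log E)^{\otimes k}$. We use the following standard facts.
\begin{itemize}
\item For a differential form $\gamma$ we have $\lord_Ed\gamma\geq\lord_E\gamma$.
\item Under a generically finite pull-back, $\lord$ is multiplied by the ramification index.
\item Logarithmic tensors pull back to logarithmic tensors under morphisms of snc pairs. If $E$ is a monomial divisor over an snc pair $(V,\Delta)$ with $\Delta$ reduced, then a frame of $\Omega^1_V(\log\Delta)$ pulls back to a frame of $\Omega^1(\log E)$.
\item A logarithmic form on a projective snc pair is closed \cite[3.2.14]{Del}.
\end{itemize}

\begin{thm}[{\cite[Theorem 1.5]{GKKP}}]\label{t.GKKP}
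Let $(V,\Delta)$ be an lc pair with $\Delta$ reduced. If a rational one-form $\beta$ is a section of $\Omega^1_V(\log\Delta)$ in codimension one, then $\lord_E\beta\geq0$ for every prime divisor $E$ over $V$.
\end{thm}

\subsection{Boundedness theorems}

\begin{thm}\label{t.bounded}
Fix positive integers $d$ and $N$ and a real number $\epsilon>0$.
\begin{enumerate}
\item \textup{\cite[Theorem 1.1]{Bir19}} There is $m=m(d)$ such that every klt Fano variety $Y$ of dimension $d$ has a divisor $mB\in|-mK_Y|$ with $(Y,B)$ lc.
\item \textup{\cite[Theorem 1.1]{Bir23}} There is $b=b(d,\epsilon)$ with the following property. If $W$ is a projective $\epsilon$-lc variety of dimension at most $d$, and $L$ is a nef and big integral divisor with $L-K_W$ pseudo-effective, then $|bL|$ defines a birational map.
\item \textup{\cite{Jia}} The klt Fano varieties $Y$ of dimension $d$ with $(-K_Y)^d\geq\epsilon$ and with alpha-invariant at least $\epsilon$ form a bounded family.
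\item \textup{\cite{Nam}} Up to graded isomorphism, there are finitely many conical symplectic varieties of dimension $2d$ whose coordinate ring is generated in degrees at most $N$.
\end{enumerate}
\end{thm}

\subsection{Normalized volumes}

Let $Z=\Spec R$ be a conical symplectic variety of dimension $2n$. Following \cite{Li}, its \emph{normalized volume} is
\[
\hvol(Z)\coloneqq\inf_v A_Z(v)^{2n}\vol(v),
\]
where $v$ runs over the valuations centred at the vertex. For an ideal $\mathfrak b$ cosupported at the vertex, and for ideals $\mathfrak b_1,\mathfrak b_2$ vanishing there, we have
\begin{equation}\label{eq.lct}
\hvol(Z)\leq\lct_0(\mathfrak b)^{2n}\,e(\mathfrak b),\qquad
\lct_0(\mathfrak b_1+\mathfrak b_2)\leq\lct_0(\mathfrak b_1)+\lct_0(\mathfrak b_2).
\end{equation}
Here $e$ is the Hilbert--Samuel multiplicity. The first inequality is in \cite{Liu}, and the second follows from the summation formula of \cite{Tak}.

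Suppose that a torus $\bT$ acts on $Z$ with $\omega$ as an eigenvector. A real cocharacter $\xi$ of $\bT$ is a \emph{Reeb vector} if every non-constant eigenfunction has positive $\xi$-degree. It then defines a valuation. Its log discrepancy is the $\xi$-degree of $\omega^n$, and its volume is
\[
\vol(\xi)=\lim_{k\to\infty}\frac{(2n)!}{k^{2n}}\dim R_{\xi\leq k},
\]
where $R_{\xi\le k}$ is spanned by the eigenfunctions of $\xi$-degree at most $k$. We write $\deg$ for the Reeb vector of the given grading.

\begin{thm}[{\cite[\S\,6]{XZ}}]\label{t.XZ}
Every conical symplectic variety $Z$ is a K-semistable Fano cone. More precisely, the grading action extends to an action of a torus $\bT$ with $\omega$ as an eigenvector, and $\hvol(Z)$ is computed by a Reeb vector $\xi$ of $\bT$.
\end{thm}

For $\bT$ one takes a maximal torus of automorphisms rescaling $\omega$ that contains the grading; by \emph{loc.\ cit.} the maximal tori are formally conjugate. See also \cite{NO,Oda}. If $\xi$ is scaled so that $\omega$ has $\xi$-degree one, then $\hvol(Z)=n^{2n}\vol(\xi)$.

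\section{Torus fibrations of bounded degree}\label{s.tori}

In this section we prove Theorem \ref{t.tori}. Its statement does not change when the grading is rescaled, so we assume that $\bC^\times$ acts effectively. We keep the notation $Y$, $s$, $\alpha$ of Lemma \ref{l.quotient}.

\subsection{Contact places}

Let $m=m(2n-1)$ be as in Theorem \ref{t.bounded}(1). Choose $f\in R_{mnl}$ such that $(Y,B)$ is lc, where $mB=\Div(f)$. Put $\rho=s^{mn}/f\in\bC(Y)$, and consider the rational tensors
\[
\sigma\coloneqq\rho\,\alpha^{\otimes mn}=\theta^{\otimes mn}/f,\qquad
\tau\coloneqq\rho\,\bigl(\alpha\wedge(d\alpha)^{n-1}\bigr)^{\otimes m}
\]
on $Y$. By Lemma \ref{l.quotient} we have $\Div(\tau)=-mB$. Moreover, $\lord_E(\alpha\wedge(d\alpha)^{n-1})\geq n\lord_E\alpha$. So every prime divisor $E$ over $Y$ satisfies
\begin{equation}\label{eq.upper}
\lord_E\sigma\ \leq\ \lord_E\tau\ =\ m\,A_{Y,B}(E)\ \in\ \bZ_{\geq0}.
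\end{equation}

\begin{defn}
A contact place is an lc place $E$ of $(Y,B)$ with $\lord_E\sigma=0$.
\end{defn}

Contact places are exceptional over $Y$. Indeed, a component $E$ of $B$ with coefficient one has $\lord_E\sigma\equiv-m$ modulo $mn$, and $n\geq2$. There may be infinitely many contact places, but finitely many of them control the others.

\begin{lem}\label{l.generators}
There is a finite set $\cE$ of contact places with the following property. If $h\in\cO(Y\setminus\Supp B)$ satisfies $\ord_Eh\geq0$ for all $E\in\cE$, then $\ord_Eh\geq0$ for all contact places $E$.
\end{lem}

\begin{proof}
Take a log resolution of $(Y,B)$. Every lc place is a monomial valuation at the generic point $\eta$ of a stratum of the divisors with coefficient one. There are finitely many such $\eta$, so we may treat them one at a time. Let $x_1,\dots,x_q$ be local equations of the divisors through $\eta$, and let $v_u$ be the monomial valuation with weights $u\in\bR^q_{\geq0}$. For a non-zero element $h$ of $\Lambda=\cO_\eta[1/x_1\cdots x_q]$, the function $u\mapsto v_u(h)$ is the minimum of finitely many integral linear forms.

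The coefficients of $\sigma$ in a logarithmic frame at $\eta$ belong to $\Lambda$. Let $C$ be the set of $u$ such that $v_u$ is non-negative on all of them. It is a rational polyhedral cone. By \S\,\ref{ss.lord} and \eqref{eq.upper}, its primitive integral vectors correspond exactly to the contact places that are monomial at $\eta$. We put the generators of its extremal rays into $\cE$. A function $h$ as in the statement belongs to $\Lambda$, and the concave homogeneous function $u\mapsto v_u(h)$ is non-negative on these rays. Hence it is non-negative on $C$.
\end{proof}

\subsection{A logarithmic contact model}

\begin{prop}\label{p.model}
There are a projective $\bQ$-factorial dlt pair $(\hY,\Theta)$, with $\hY$ birational to $Y$ and $\Theta$ reduced, and an effective semi-ample $\bQ$-divisor $M$ on $\hY$ such that the following hold.
\begin{enumerate}
\item $K_{\hY}+\Theta+M\sim_\bQ0$, and $(\hY,\Theta+M)$ has the same log discrepancies as $(Y,B)$.
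\item Every prime divisor of $\hY$ that is not contained in $\Theta$ is a divisor on $Y$.
\item If $h\in\bC(Y)$ and $k\in\bZ_{\geq0}$ satisfy $\Div(h)+kmM\geq0$ on $\hY$, then $hf^k\in R$.
\item $\lord_E\sigma\geq-m\ord_EM$ for every prime divisor $E$ over $\hY$.
\item Every log discrepancy of $(\hY,\Theta)$ is either zero or at least $1/m$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply \cite[Corollary 1.4.3]{BCHM} to the klt log Fano pair $(Y,(1-\epsilon)B)$ with $0<\epsilon\ll1$. We get a $\bQ$-factorial variety $Y'$ of Fano type and a birational morphism $Y'\to Y$ whose exceptional divisors are the members of $\cE$. Write the crepant pull-back of $K_Y+B$ as $K_{Y'}+\Theta'+M'$, where $\Theta'=\sum_{E\in\cE}E$ and $M'$ is the strict transform of $B$.

Run an $M'$-MMP $Y'\dashrightarrow Y''$, and let $\Theta''$ and $M''$ be the transforms of $\Theta'$ and $M'$. Then $M''$ is semi-ample, and $(Y'',\Theta''+M'')$ is crepant to $(Y,B)$. In particular $(Y'',\Theta'')$ is lc. We check (1)--(5) for $(Y'',\Theta'',M'')$. They then hold for a $\bQ$-factorial dlt modification $(\hY,\Theta)$ of $(Y'',\Theta'')$, with $M$ the pull-back of $M''$.

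Properties (1) and (2) are clear. On a common resolution, the pull-back of $M''$ is at most that of $M'$. Hence
\begin{equation}\label{eq.sections}
\Div(h)+kmM''\geq0\ \text{ on }Y''\quad\Longrightarrow\quad\Div(h)+kmM'\geq0\ \text{ on }Y'.
\end{equation}
Pushing forward to $Y$ gives (3).

For (4), we work on an open subset of $Y''$ where $qmM''=\Div(w)$ for some $q>0$ and some function $w$. Let $P$ be a prime divisor of this open subset. Then
\[
\ord_P(w\rho^q)=
\begin{cases}
qmn\cdot\ord_P\Div(s)&\text{if }P\not\subset\Theta'',\\
-qmn\cdot\lord_P\alpha&\text{if }P\subset\Theta''.
\end{cases}
\]
The first line holds because $P$ is a divisor on $Y$, and the second because $P$ is a contact place. Therefore the normalized cover obtained by adjoining a $qmn$-th root $\zeta$ of $w\rho^q$ is \'etale in codimension one. Together with the preimage of $\Theta''$, it is an lc pair. By the formula above and Lemma \ref{l.quotient}(2), the form $\beta=\zeta\alpha$ is a logarithmic form on this pair in codimension one. Since $\beta^{\otimes qmn}=w\sigma^{\otimes q}$, Theorem \ref{t.GKKP} gives (4).

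For (5), suppose that
\[
A_{Y'',\Theta''}(E)=A_{Y,B}(E)+\ord_EM''<1/m.
\]
By \eqref{eq.upper} we have $A_{Y,B}(E)=0$ and $\lord_E\sigma\leq0$. By (4), the integer $\lord_E\sigma$ is greater than $-1$. So $E$ is a contact place. As $M''$ is semi-ample, there are $k>0$ and $h$ such that $\Div(h)+kmM''$ is effective and does not contain the centre of $E$. By \eqref{eq.sections}, the function $h$ satisfies the assumptions of Lemma \ref{l.generators}. Thus $0\leq\ord_Eh=-km\ord_EM''$, and so $A_{Y'',\Theta''}(E)=0$.
\end{proof}

\subsection{The general fibres}

Let $\phi\colon\hY\to S$ be the contraction defined by $M$. Then $M=\phi^*M_S$ for an effective ample $\bQ$-divisor $M_S$, and $S^\circ=S\setminus\Supp M_S$ is affine. We regard $f$ as the coordinate of a copy of $\bC^\times$.

The open subset $Z_f=\Spec R[1/f]$ of $Z$ is the normalization of $(Y\setminus\Supp B)\times\bC^\times$ in $\bC(Z)$. Let $\hZ$ be the normalization of $(\hY\setminus\Supp M)\times\bC^\times$ in the same field. Consider the Stein factorization
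\[
\hZ\longrightarrow Z_0\longrightarrow S^\circ\times\bC^\times.
\]
By Proposition \ref{p.model}(3) we have $\cO(S^\circ)\subset R[1/f]$, so there is also a morphism $Z_f\to Z_0$.

Fix a general point $z\in Z_0$, with image $y\in S$. Let $F\subset Z_f$ and $\oF\subset\hZ$ be the fibres over $z$, and let $r$ be their dimension. They are birational normal varieties, with $F$ affine and $\oF$ projective. The map $\oF\to\phi^{-1}(y)$ is finite. Let $\Theta_F\subset\oF$ be the reduced preimage of $\Theta$.

By Proposition \ref{p.model}(2) and Lemma \ref{l.quotient}(1), outside a subset of codimension two, $\hY\setminus\Supp(\Theta+M)$ is an open subset of $Y\setminus\Supp B$ over which $Z_f$ is a $\bC^\times$-torsor. This has two consequences.
\begin{itemize}
\item Outside a subset of codimension two, $\oF\setminus\Theta_F$ is an open subset of $F$.
\item The map $\oF\to\phi^{-1}(y)$ is \'etale in codimension one away from $\Theta_F$. Hence $K_{\oF}+\Theta_F\sim_\bQ0$.
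\end{itemize}

\begin{prop}\label{p.fibres}
The fibre $F$ is isotropic and isomorphic to $(\bC^\times)^r$. The variety $\oF$ is toric, with toric boundary $\Theta_F$.
\end{prop}

\begin{proof}
By Proposition \ref{p.model}(4), the tensor $\sigma$ is logarithmic on a log resolution of $\hY\setminus\Supp M$. We have $\theta^{\otimes mn}=f\sigma$, and $f$ is a unit on $\hZ$. So there are a resolution $\widetilde Z\to\hZ$ and an snc divisor $\widetilde\Delta$ on it such that $\theta$ and $\omega=d\theta$ are logarithmic forms on $(\widetilde Z,\widetilde\Delta)$. As $z$ is general, this pair is log smooth over a neighbourhood of $z$. Let $\widetilde F$ be its fibre.

The logarithmic form $\theta|_{\widetilde F}$ is closed, so $F$ is isotropic. For $v\in T_zZ_0$, choose local lifts $\widetilde v$ of $v$ to $T_{\widetilde Z}(-\log\widetilde\Delta)|_{\widetilde F}$ and put
\[
\beta_v\coloneqq\omega(\widetilde v,\cdot)|_{\widetilde F}.
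\]
By isotropy this does not depend on the lifts. Thus $\beta_v$ is a logarithmic form on $\widetilde F$, and in particular it is closed. The same formula, read on $Z$, shows that the $\beta_v$ are regular on $F\cap Z_{\reg}$. They span the cotangent bundle of $F$ there, since $\omega$ is non-degenerate. Note that $F\setminus Z_{\reg}$ has codimension at least two in $F$.

Choose generically independent forms $\beta_1,\dots,\beta_r$ among the $\beta_v$. They are sections of $\Omega^1_{\oF}(\log\Theta_F)$ in codimension one. Their wedge product is a non-zero section of $K_{\oF}+\Theta_F\sim_\bQ0$, so they form a frame in codimension one.

We now argue as for manifolds with trivial logarithmic tangent bundle (cf.\ \cite{Win}). The dual frame consists of commuting vector fields, and it is a basis of the Lie algebra of $G=\Aut^0(\oF,\Theta_F)$. So $G$ is a commutative algebraic group with a free open orbit, which agrees with $\oF\setminus\Theta_F$ in codimension one. It follows that $\cO(F)\subset\cO(G)$. As $F$ is affine, the affinization of $G$ is birational, so $G$ is affine. Hence $G\cong(\bC^\times)^{r-a}\times\bC^a$.

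The invariant one-forms of $G$ are the linear combinations of the $\beta_j$, so they are logarithmic on $\widetilde F$. The differential of a non-constant rational function is never logarithmic along its poles. Therefore $a=0$, and $\oF$ is toric with boundary $\Theta_F$. Finally, for a character $\chi$ of $G$, the form $d\chi/\chi$ is regular on $F\cap Z_{\reg}$. Thus $\chi$ is a unit on $F$, and $\cO(F)=\cO(G)$.
\end{proof}

\begin{lem}\label{l.centre}
There is a stratum $W$ of $(\hY,\Theta)$, possibly $\hY$ itself, such that $W\to S$ is surjective and generically finite of degree at most $3^{n^2}$.
\end{lem}

\begin{proof}
If $r=0$, we take $W=\hY$. Otherwise, a torus fixed point of $\oF$ is an lc centre of $(\oF,\Theta_F)$. Its image is then a zero-dimensional lc centre of $(\phi^{-1}(y),\Theta|_{\phi^{-1}(y)})$. As $y$ is general, this point lies on a stratum $W$ that is generically finite over $S$.

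Over a small open subset $U\subset Z_0$, the monodromy permutes the components of $\Theta_F$. The character lattice of $G$ is the group of numerically trivial divisors supported on $\Theta_F$. So the monodromy acts on it through a finite subgroup of $\mathrm{GL}_r(\bZ)$. This subgroup embeds in $\mathrm{GL}_r(\bZ/3)$, and $r\leq n$ by isotropy, so its order is at most $3^{n^2}$. A loop that acts trivially on the lattice fixes each ray of the fan, and hence each torus fixed point. Our fixed point therefore has at most $3^{n^2}$ conjugates.

Since $\bC(S)$ is algebraically closed in $\bC(Z)$, the general fibres of $U\to S$ are irreducible. So the monodromy is transitive on $W\cap\phi^{-1}(y)$, and the bound follows.
\end{proof}

\subsection{Proof of Theorem \ref{t.tori}}

Let $W$ be as in Lemma \ref{l.centre}. By adjunction \cite[\S\,4.2]{Kol13}, we have $(K_{\hY}+\Theta)|_W=K_W+\Delta_W$, where $(W,\Delta_W)$ is dlt and the coefficients of $\Delta_W$ are $1$ or of the form $1-1/q$ with $q\in\bZ_{>0}$. The divisor $M_W=M|_W$ is effective, nef and big, and $K_W+\Delta_W+M_W\sim_\bQ0$.

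\smallskip
\emph{Step 1. The singularities of $W$.} Any prime divisor over $W$ appears on the strict transform of $W$ in some log resolution of $(\hY,\Theta+M)$ that is an isomorphism at the generic point of $W$. Adjunction on this resolution shows that every log discrepancy of $(W,\Delta_W)$ is $1$ or a log discrepancy of $(\hY,\Theta)$. The same holds for the pairs $(W,\Delta_W+M_W)$ and $(\hY,\Theta+M)$.

By Proposition \ref{p.model}(5), the integers $q$ above are at most $m$. By \eqref{eq.upper}, the divisor $m(\Delta_W+M_W)$ is integral. Hence $m!\,M_W$ is integral.

Let $W'\to W$ be a small $\bQ$-factorialization. If $E$ is not an lc place of $(W,\Delta_W)$, then $A_{W'}(E)\geq A_{W,\Delta_W}(E)\geq1/m$. If $E$ is an lc place, then its centre meets the smooth locus of $W$, so $A_{W'}(E)\geq1$. Thus $W'$ is $\frac1m$-lc.

\smallskip
\emph{Step 2. The functions.} We apply Theorem \ref{t.bounded}(2) to $W'$ and the pull-back of $m!\,M_W$. This gives an integer $b'$, depending only on $n$, such that $\bC(W)$ is generated by functions $h$ with $\Div(h)+b'M_W\geq0$.

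The $j$-th coefficient $a_j$ of the characteristic polynomial of such an $h$ over $\bC(S)$ satisfies $\Div(a_j)+jb'M_S\geq0$, and $j\leq3^{n^2}$. The field $\bC(W)$ is algebraic over the field generated by all these coefficients. So we can choose a transcendence basis $h_2,\dots,h_p$ of $\bC(S)$ among them, where $p=\dim S+1$. Set $k=3^{n^2}b'$. By Proposition \ref{p.model}(3), the functions
\[
g_1=f^k,\quad g_2=h_2f^k,\quad\dots,\quad g_p=h_pf^k
\]
belong to $R_{Dl}$, where $D=kmn$ depends only on $n$.

A general fibre of $g$ lies in $Z_f$, and $g|_{Z_f}$ factors through a dominant generically finite map $Z_0\to\bC^p$. So this fibre is a disjoint union of general fibres of $Z_f\to Z_0$. The first assertion now follows from Proposition \ref{p.fibres}.

\smallskip
\emph{Step 3. Invariance.} Choose a rational cocharacter $\nu$ of $\bS$ that pairs non-trivially with every non-zero weight of $\bS$ in $R_{\leq2Dl}$. After rescaling $\nu$, we may assume that
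\[
|\langle\nu,\chi\rangle|\leq\frac{j}{3Dl}\quad\text{for every $j$ and every weight $\chi$ of }R_j.
\]
Then $\deg+\nu$ is a positive rational grading in which $\omega$ has degree $l$. We apply the first assertion to it. An eigenfunction of degree $j$ and weight $\chi$ with $j+\langle\nu,\chi\rangle=Dl$ has $j\leq2Dl$. So the integer $\langle\nu,\chi\rangle$ has absolute value less than one, which forces $\chi=0$ and $j=Dl$. The resulting functions are therefore $\bS$-invariant and belong to $R_{Dl}$. \qed

\begin{example}\label{e.Dk}
On the Du Val surface $x^2=zy^2+z^{k-1}$ with $k\geq4$, the functions $x,y,z$ have degrees $k-1,k-2,2$, and the symplectic form has weight one. Let $Z$ be the product of two copies of this surface. The map $(z_1,z_2)\colon Z\to\bC^2$ has general fibre $(\bC^\times)^2$, and every function of degree less than $k-2$ factors through it. So positive-dimensional fibres cannot be avoided in Theorem \ref{t.tori}. They are not orbits of a Hamiltonian action, because $R_1=0$.
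\end{example}

\section{Finiteness of symplectic orbifold cones}\label{s.finite}

If $\dim X=1$ and $\varphi_X$ is birational, then $X\cong\bP^1$. So we assume that $n\geq2$ in this section.

\subsection{Recovering the variety from its cone}

\begin{prop}\label{p.recover}
Let $Z$ be a conical symplectic variety of dimension $2n$ and weight one. There are only finitely many normal projective varieties $X$ such that $\cZ_X$ is a symplectic orbifold cone isomorphic to $Z$ as a graded variety.
\end{prop}

\begin{proof}
The klt Fano variety $Y=\Proj\cO(Z)$ has finitely many exceptional divisors with log discrepancy at most one. Let $Y^t\to Y$ be a $\bQ$-factorial model extracting exactly these \cite[Corollary 1.4.3]{BCHM}. It is of Fano type, and hence a Mori dream space. So only finitely many varieties occur as $\Proj$ of the section ring of a divisor on $Y^t$ \cite{HK}. We show that every $X$ in the statement is one of them.

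The map $\varphi_X$ induces a birational map from $P=\bP T_{X_{\reg}}$ to $Y$. Let $E$ be a prime divisor on $P$. Choose $k>0$ and $h\in S(X)_{kn}$ not vanishing at the generic point of the centre of $E$ on $Y$. With the notation of Lemma \ref{l.quotient} for $\cZ_X$, consider
\[
\tau_h=\frac{s^{kn}}h\bigl(\alpha\wedge(d\alpha)^{n-1}\bigr)^{\otimes k}.
\]
Its divisor on $Y$ is $-\Div(h)$. Since $\theta$ is also the contact form of $P$, its divisor on $P$ is minus the divisor of $h\in H^0(P,\cO_P(kn))$. Therefore $kA_Y(E)=\lord_E\tau_h\leq k$. So every prime divisor of $P$ is a divisor on $Y^t$.

Let $A$ be an ample Cartier divisor on $X$. Let $A_P$ and $A^t$ be its pull-backs under $P\to X$ and $Y^t\dashrightarrow X$. Then
\[
H^0(X,jA)\subset H^0(Y^t,jA^t)\subset H^0(P,jA_P)=H^0(X_{\reg},jA)=H^0(X,jA)
\]
for all $j\geq0$. Hence $X$ is $\Proj$ of the section ring of $A^t$.
\end{proof}

\subsection{A lower bound for the normalized volume}

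\begin{prop}\label{p.volume}
There is $v=v(n,\delta)>0$ such that $\hvol(\cZ_X)\geq v$ for every $X$ as in Theorem \ref{t.main}.
\end{prop}

\begin{proof}
Suppose that there is a sequence $X_i$ with $\hvol(\cZ_{X_i})\to0$. Let $\bT_i$ and $\xi_i$ be given by Theorem \ref{t.XZ}, with $\omega$ of $\xi_i$-degree one. Let $\bS_i\subset\bT_i$ be the identity component of the stabilizer of $\omega$. Then $\xi_i=\deg+\nu_i$ for a real cocharacter $\nu_i$ of $\bS_i$, and $\vol(\xi_i)\to0$. Theorem \ref{t.tori} gives a tuple $g^{(i)}$ of $\bS_i$-invariant elements of $S(X_i)_D$. After passing to a subsequence, its length $p$ does not depend on $i$. Put $r=2n-p$.

\smallskip
\emph{Step 1. The $g^{(i)}$ fit into a family.} Call a sequence of points of a variety \emph{generic} if each proper closed subset contains only finitely many of its terms. By Noetherianity, any sequence in a scheme of finite type has a subsequence that is generic in some closed subvariety. We pass to subsequences without further mention.

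The $X_i$ form a bounded family. So they are the fibres of a flat projective morphism $\cX\to T$, with normal fibres, over a generic sequence $t_i\in T$. Let $\cX^\circ$ be the smooth locus of this morphism. After shrinking $T$, the reflexive hull of $\Sym^DT_{\cX^\circ/T}$ restricts to a reflexive sheaf on every fibre, and its direct image commutes with base change. The spaces $S(X_t)_D^{\oplus p}$ then form a vector bundle over $T$. We replace $T$ by a subvariety of its total space in which the points $g^{(i)}$ are generic.

We may thus assume that $T$ is smooth and affine, and that the relative cotangent bundle $\cU$ of $\cX^\circ/T$ carries functions $g=(g_1,\dots,g_p)$ which restrict to $g^{(i)}$ over $t_i$. They define a dominant morphism $\cU\to T\times\bC^p$.

\smallskip
\emph{Step 2. The characters of the fibres extend.} Choose a dense open subset $V\subset T\times\bC^p$, a connected finite \'etale cover $V'\to V$, and a connected component $\cF$ of $\cU_V\times_VV'$, such that $\cF\to V'$ has a log smooth projective compactification $\overline\cF$. We choose them so that $\overline\cF$ and each of its boundary components have connected fibres over $V'$. We replace $T$ by an open subset of its normalization in $\bC(V')$. Then the general fibres of $\cF\to T$ are irreducible.

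Take a point of $V'$ over $(t_i,z)$, with $i$ large and $z$ general. Since $\varphi_{X_i}$ is birational, the fibre of $\cF$ over this point has a birational morphism to $(\bC^\times)^r$. The $r$ coordinates give units on this fibre. The divisor of each of them is the restriction of a divisor $\Gamma$ supported on the boundary of $\overline\cF$. The compactified fibre is rational, so it has $H^1(\cO)=0$. Hence the trivialization of $\cO(\Gamma)$ on it extends over a neighbourhood of our point in $V'$.

After shrinking $V$, we obtain units $u_1,\dots,u_r$ on $\cF$ that are algebraically independent on the general fibre of $\cF\to V'$. We may assume that $V=\{c\neq0\}$ for some $c\in\cO(T)[g_1,\dots,g_p]$. Let $e$ be the degree of the finite \'etale map $\cF\to\cU_V$, and let
\[
x^e+a_{j,1}x^{e-1}+\dots+a_{j,e}
\]
be the characteristic polynomial of $u_j$. Its constant term is a unit on $\cU_V$. For some $k$, the functions
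\begin{equation}\label{eq.functions}
g_1,\dots,g_p,\qquad c^ka_{j,q},\qquad c^ka_{j,e}^{-1}\qquad(1\leq j\leq r,\ 1\leq q\leq e)
\end{equation}
are regular on $\cU$. Let $C$ be an upper bound for their degrees as polynomials on the cotangent spaces.

\smallskip
\emph{Step 3. Their $\xi_i$-degrees are bounded.} Take $i$ large and restrict everything to the fibre over $t_i$. The functions \eqref{eq.functions} become elements of $S(X_i)_{\leq C}$. They include $2n$ algebraically independent ones, because $g_1,\dots,g_p,u_1,\dots,u_r$ are algebraic over them.

By flat base change, the domain $\cO(\cF_{t_i})$ is a direct factor of $S(X_i)\otimes_{\bC[g]}\cO(V'_{t_i})$. As $g^{(i)}$ is $\bS_i$-invariant, this domain is graded by the character group of $\bS_i$. A unit in a domain graded by a lattice is homogeneous. So $u_j$ has some weight $\chi_j$. Then $c^ka_{j,q}$ has weight $q\chi_j$, and $c^ka_{j,e}^{-1}$ has weight $-e\chi_j$.

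The last function is non-zero and $\xi_i$ is a Reeb vector, so
\[
C-e\langle\nu_i,\chi_j\rangle\geq0.
\]
The same argument for $c^ka_{j,e}$ gives $C+e\langle\nu_i,\chi_j\rangle\geq0$. Therefore all the functions \eqref{eq.functions} belong to $S(X_i)_{\xi_i\leq2C}$. Counting monomials in $2n$ independent ones, we get $\vol(\xi_i)\geq(2C)^{-2n}$. As $C$ does not depend on $i$, this is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{t.main}}

We first turn the volume bound into a degree bound. The estimate for thresholds below is a special case of the Izumi type inequalities used by Z.~Zhuang in \cite{Zhu}; we include the short argument.

\begin{lem}\label{l.finite-cones}
Fix $v,v'>0$. There are only finitely many conical symplectic varieties $Z$ of dimension $2n$ and weight one with $\hvol(Z)\geq v$ and $\vol(\deg)\leq v'$.
\end{lem}

\begin{proof}
Write $Z=\Spec R$ and $Y=\Proj R$. The action is effective because the weight is one. Fix an integer $N\geq(n+1)^{2n}v'/v$.

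Let $0\neq h\in R_\gamma$ with $\gamma>0$, and put $\lambda=\gamma\lct_0(h)$. For $k$ sufficiently divisible, we complete $h^k$ to a system of parameters by $x_1,\dots,x_{2n-1}\in R_{Nk\gamma}$. The ideal $\mathfrak b$ that they generate has multiplicity $\vol(\deg)(k\gamma)^{2n}N^{2n-1}$. The valuation $\deg$ has log discrepancy $n$, so $\lct_0(x_1,\dots,x_{2n-1})\leq n/(Nk\gamma)$. By \eqref{eq.lct},
\[
v\leq\Bigl(\frac{\lambda}{k\gamma}+\frac n{Nk\gamma}\Bigr)^{2n}e(\mathfrak b)\leq(N\lambda+n)^{2n}\,\frac{v'}N.
\]
Hence $\lambda\geq1/N$. By Lemma \ref{l.quotient}(3), the alpha-invariant of $Y$ is at least $1/(nN)$. We also have
\[
(-K_Y)^{2n-1}=n^{2n-1}\vol(\deg)\geq v/n.
\]
So the varieties $Y$ form a bounded family by Theorem \ref{t.bounded}(3).

There is then a uniform $q$ such that $-qK_Y$ is Cartier and base point free. Thus $R$ has a homogeneous system of parameters of degree $qn$. The ring $R$ is Cohen--Macaulay, and its canonical module is generated by $\omega^n$, which has degree $n$. So the quotient of $R$ by these parameters vanishes in degrees greater than $2qn^2-n$. It follows that $R$ is generated in degrees at most $2qn^2$, and Theorem \ref{t.bounded}(4) applies.
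\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
The sheaf $\Omega^1_X(2A)$ is globally generated, so there is an injection $T_{X_{\reg}}\hookrightarrow\cO_{X_{\reg}}(2A)^{\oplus n}$. Therefore
\[
\dim S(X)_k\leq\binom{k+n-1}{n-1}h^0(X,2kA).
\]
This bounds $\vol(\deg)$ from above in terms of $n$ and $\delta$. By Proposition \ref{p.volume} and Lemma \ref{l.finite-cones}, there are finitely many possibilities for $\cZ_X$. By Proposition \ref{p.recover}, there are finitely many possibilities for $X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.main}]
Fano manifolds of dimension $n$ form a bounded family \cite{KMM}, so (1) follows from Theorem \ref{t.main} and \cite[Theorem 1.3]{FL}. For (2), we use \cite[Theorem 1.1]{Bir21} in place of \cite{KMM}. The countability in (3) follows by letting $n$ and $\delta$ vary. The class of varieties in (3) is stable under the automorphisms of the field $\bC$. So each member has countably many conjugates up to isomorphism, and it is therefore defined over $\overline\bQ$ \cite{GD}.
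\end{proof}

\subsection{Examples}\label{ss.examples}

The following examples show that both assumptions of Corollary \ref{c.main}(1) are needed.

\begin{example}
For every Hirzebruch surface $X$, the variety $\bP T_X$ is of Fano type, since $X$ is toric \cite{FL}. So without a boundedness assumption there are infinitely many examples in dimension two.
\end{example}

\begin{example}
Let $V$ be a smooth cubic threefold, and let $X=\bP(\cO_V\oplus\cO_V(1))$. Denote by $E$ the negative section and by $H$ the pull-back of $\cO_V(1)$. The nef cone of $X$ is spanned by $H$ and the big class $E+H$. Thus $-K_X=2(E+H)+H$ is ample. The line bundle $T_{X/V}=\cO_X(2E+H)$ is big, so $T_X$ is big (cf.\ \cite{HLS}). Since $V$ is the base of the only elementary contraction of fibre type of $X$, these Fano fourfolds vary in moduli.
\end{example}

The last example has Picard number two. For Picard number one, A.~H\"oring and J.~Liu classified the Fano threefolds with big tangent bundle, and their list is finite \cite{HL}. We do not know the answer to the following question. By Corollary \ref{c.main}, a positive answer would extend this finiteness to every dimension.

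\begin{question}
Let $X$ be a Fano manifold of Picard number one with big tangent bundle. Is $\bP T_X$ of Fano type?
\end{question}

\begin{thebibliography}{BCHM10}

\bibitem[AB04]{AB} V.~Alexeev and M.~Brion, \emph{Boundedness of spherical Fano varieties}, The Fano Conference, Univ. Torino, 2004, 69--80.

\bibitem[Bea00]{Bea} A.~Beauville, \emph{Symplectic singularities}, Invent. Math. 139 (2000), 541--549.

\bibitem[Bir19]{Bir19} C.~Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. 190 (2019), 345--463.

\bibitem[Bir21]{Bir21} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021), 347--405.

\bibitem[Bir23]{Bir23} C.~Birkar, \emph{Geometry of polarised varieties}, Publ. Math. IH\'ES 137 (2023), 47--105.

\bibitem[BCHM10]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010), 405--468.

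\bibitem[BB92]{BB} A.~Borisov and L.~Borisov, \emph{Singular toric Fano varieties}, Mat. Sb. 183 (1992), 134--141.

\bibitem[BFN18]{BFN} A.~Braverman, M.~Finkelberg and H.~Nakajima, \emph{Towards a mathematical definition of Coulomb branches of $3$-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. 22 (2018), 1071--1147.

\bibitem[Del71]{Del} P.~Deligne, \emph{Th\'eorie de Hodge, II}, Publ. Math. IH\'ES 40 (1971), 5--57.

\bibitem[FL24]{FL} B.~Fu and J.~Liu, \emph{Symplectic singularities arising from algebras of symmetric tensors}, arXiv preprint, 2024.

\bibitem[GD06]{GD} G.~Gonz\'alez-Diez, \emph{Variations on Belyi's theorem}, Q. J. Math. 57 (2006), 339--354.

\bibitem[GKKP11]{GKKP} D.~Greb, S.~Kebekus, S.~Kov\'acs and T.~Peternell, \emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES 114 (2011), 87--169.

\bibitem[HL21]{HL} A.~H\"oring and J.~Liu, \emph{Fano manifolds with big tangent bundle: a characterisation of $V_5$}, arXiv:2110.07237.

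\bibitem[HLS20]{HLS} A.~H\"oring, J.~Liu and F.~Shao, \emph{Examples of Fano manifolds with non-pseudoeffective tangent bundle}, arXiv:2003.09476.

\bibitem[HK00]{HK} Y.~Hu and S.~Keel, \emph{Mori dream spaces and GIT}, Michigan Math. J. 48 (2000), 331--348.

\bibitem[Jia20]{Jia} C.~Jiang, \emph{Boundedness of $\bQ$-Fano varieties with degrees and alpha-invariants bounded from below}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020), 1235--1248.

\bibitem[JL26]{JL} T.~Jiang and J.~Li, \emph{Homogeneity of convex rationally connected varieties}, arXiv:2612.40929.

\bibitem[Kol04]{Kol04} J.~Koll\'ar, \emph{Seifert $\mathbb G_m$-bundles}, arXiv:math/0404386.

\bibitem[Kol13]{Kol13} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Math. 200, 2013.

\bibitem[KMM92]{KMM} J.~Koll\'ar, Y.~Miyaoka and S.~Mori, \emph{Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. 36 (1992), 765--779.

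\bibitem[Li18]{Li} C.~Li, \emph{Minimizing normalized volumes of valuations}, Math. Z. 289 (2018), 491--513.

\bibitem[Liu18]{Liu} Y.~Liu, \emph{The volume of singular K\"ahler--Einstein Fano varieties}, Compos. Math. 154 (2018), 1131--1158.

\bibitem[Nam16]{Nam} Y.~Namikawa, \emph{A finiteness theorem on symplectic singularities}, Compos. Math. 152 (2016), 1225--1236.

\bibitem[NO25]{NO} Y.~Namikawa and Y.~Odaka, \emph{Canonical torus action on symplectic singularities}, arXiv preprint, 2025.

\bibitem[Oda26]{Oda} Y.~Odaka, \emph{Symplectic singularity as hyperK\"ahler cone}, arXiv:2610.35510.

\bibitem[Tak06]{Tak} S.~Takagi, \emph{Formulas for multiplier ideals on singular varieties}, Amer. J. Math. 128 (2006), 1345--1362.

\bibitem[Win04]{Win} J.~Winkelmann, \emph{On manifolds with trivial logarithmic tangent bundle}, Osaka J. Math. 41 (2004), 473--484.

\bibitem[XZ26]{XZ} C.~Xu and Z.~Zhuang, \emph{Stable degeneration, non-degenerate forms, and Kaledin's conjecture}, with an appendix by H.~Guenancia, arXiv:2606.02401.

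\bibitem[Zhu24]{Zhu} Z.~Zhuang, \emph{On boundedness of singularities and minimal log discrepancies of Koll\'ar components, II}, Geom. Topol. 28 (2024).

\end{thebibliography}

\end{document}
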